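\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cOs}{\mathcal O_{\rm sec}}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}

\begin{document}

\title[Analyticity of Big Bang Singularities]
{The Analyticity of Quiescent Big Bang Singularities\\ and the Openness of Fuchsian Solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Einstein--scalar field equations, vacuum included, and prove that a quiescent big bang singularity is real analytic if the Cauchy data are real analytic. The solution is then one of the Fuchsian solutions of Andersson and Rendall and of Damour, Henneaux, Rendall and Weaver, and its long wavelength expansion converges. We deduce that the Fuchsian solutions form an open set among all analytic solutions, in the $C^\infty$-topology of Cauchy data.
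\end{abstract}

\maketitle

\section{Introduction}\label{sec-Intro}

Near a cosmological singularity, a solution of the Einstein equations is expected either to oscillate or to settle down, at each point of space, to a Kasner solution. The second behavior is called quiescent. Lifshitz and Khalatnikov \cite{LK} described it by a formal expansion, and Belinskii and Khalatnikov \cite{BK} observed that a scalar field makes this description consistent with the full number of free functions. Two rigorous theories have since been developed. One prescribes analytic data on the singularity and solves a Fuchsian system \cite{KR}, \cite{AR}, \cite{DHRW}. The other starts from Cauchy data and proves by energy estimates that a singularity forms \cite{RS}, \cite{FRS}, \cite{OPR}. In this paper, we show that for analytic Cauchy data the second theory leads to the solutions of the first.

Let $\Sigma$ be a closed analytic manifold of dimension $n\ge3$. We consider globally hyperbolic solutions, with Cauchy hypersurface $\Sigma$, of
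\begin{equation}\label{eq-Einstein}
\Ric_g=d\phi\otimes d\phi,\qquad \Box_g\phi=0.
\end{equation}
On a spacelike hypersurface, we denote by $\nu$ the future unit normal, by $h$ and $k$ the first and second fundamental forms, and by $\theta=\tr_hk$ the mean curvature. Initial data $(h,k,\phi,\nu\phi)$ are always assumed to satisfy the constraints, and their development means the maximal globally hyperbolic one.

A self-adjoint endomorphism with trace $1$ and eigenvalues $p_1,\dots,p_n$ is {\it subcritical} if
\begin{equation}\label{eq-Subcritical}
p_I+p_J-p_B<1\quad\text{for all }I\ne J\text{ and all }B.
\end{equation}
For $n=3$, this means that all $p_I$ are positive. {\it Asymptotic data} consist of a Riemannian metric $\cH$, a subcritical field $\cK$ of $\cH$-self-adjoint endomorphisms, and functions $\Psi,\Phi$ on $\Sigma$, with
\begin{equation}\label{eq-AsymptoticConstraints}
\tr\cK^2+\Psi^2=1,\qquad \operatorname{div}_{\cH}\cK=\Psi\,d\Phi.
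\end{equation}
The vacuum case $\Psi=0$ is possible for $n\ge10$ \cite{DHS}. Given such data, set
$$h^\circ=\cH(t^{\cK}\cdot,t^{\cK}\cdot),\qquad \phi^\circ=\Psi\log t+\Phi.$$
We say that a solution has a {\it Fuchsian singularity} if the past of some Cauchy hypersurface is $(0,t_0]\times\Sigma$, with $g=-dt^2+h(t)$ and $\phi$ analytic, and if there are analytic asymptotic data and $\alpha>0$ such that
\begin{equation}\label{eq-Fuchsian}
(h^\circ)^{-1}h-\Id,\quad th^{-1}k-\cK,\quad \phi-\phi^\circ,\quad t\partial_t\phi-\Psi\quad\text{are }O(t^\alpha).
\end{equation}
Here we require that, near each point of $\Sigma$ and for small $t$, these quantities extend holomorphically to a complex neighborhood independent of $t$, and that the bounds hold there. Andersson and Rendall \cite{AR}, for $n=3$, and Damour, Henneaux, Rendall and Weaver \cite{DHRW}, in general, proved the following result. {\it All analytic asymptotic data are attained by a solution with a Fuchsian singularity.}

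These solutions are general in the sense that they depend on the right number of free functions. It is natural to expect that they fill an open set; see the discussion in Section 1.3 of \cite{DHRW}. To our knowledge, this has remained unproved. The question is one of regularity: if the Cauchy data are analytic, must the data on the singularity be analytic?

In the smooth category much is known. Rodnianski and Speck \cite{RS} proved the stability of the isotropic big bang, and Fournodavlos, Rodnianski and Speck \cite{FRS} that of all subcritical Kasner solutions. Oude Groeniger, Petersen and Ringstr\"om \cite{OPR} gave a criterion for singularity formation which does not refer to a background solution. Franco-Grisales and Ringstr\"om \cite{FGR} proved that the resulting solutions induce smooth data on the singularity in the sense of \cite{R26}. Localized results were obtained in \cite{BO}, \cite{BOZ}, \cite{Zheng} and \cite{FG}. These works give finitely differentiable or smooth limits.

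We formulate their common behavior as follows. On a hypersurface with $\theta>0$, the expansion-normalized quantities of \cite{R26}, \cite{OPR} are
\begin{equation}\label{eq-Normalized}
\widehat\cK=\frac{h^{-1}k}{\theta},\quad \widehat\cH=h(\theta^{\widehat\cK}\cdot,\theta^{\widehat\cK}\cdot),\quad
\widehat\Psi=\frac{\nu\phi}{\theta},\quad \widehat\Phi=\phi+\widehat\Psi\log\theta.
\end{equation}
We call a solution {\it quiescent} if there is a sequence of smooth embeddings of $\Sigma$ as spacelike Cauchy hypersurfaces along which

(i) $\min\theta\to\infty$ and $\|\log\theta\|_{C^m}=O(\log\min\theta)$ for every $m$;

(ii) the quantities \eqref{eq-Normalized} converge in $C^\infty$, the limit of $\widehat\cH$ is positive definite, and the limit of $\widehat\cK$ is subcritical.

\noindent The second part of (i) is automatic for constant mean curvature. By \cite{FGR}, the solutions of \eqref{eq-Einstein} obtained in the main theorem of \cite{OPR} are quiescent. Our main result is the following.

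\begin{theorem}\label{thm-Analyticity}
If the development of analytic initial data on $\Sigma$ is quiescent, then it has a Fuchsian singularity.
\end{theorem}

No symmetry is assumed, and the eigenvalues may have any multiplicities, which may vary from point to point. The same proof answers the question of openness.

\begin{theorem}\label{thm-Open}
The analytic initial data whose developments have a Fuchsian singularity form an open subset of all analytic initial data on $\Sigma$, in the $C^\infty$-topology.
\end{theorem}

For example, a subcritical Kasner solution on the torus has a neighborhood, in some $C^\ell$-norm, in which all analytic data produce Fuchsian singularities. The perturbation need not be small in any analytic norm, and its radius of analyticity may be arbitrarily small.

We now turn to expansions. For $g=-dt^2+h$ and $\cK_t=th^{-1}k$, the evolution equations are $t\partial_th=2h\cK_t$ and
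\begin{align}\label{eq-Gaussian}\begin{split}
t\partial_t\cK_t+(\tr\cK_t-1)\cK_t&=-z\,t^2h^{-1}(\Ric_h-d\phi\otimes d\phi),\\
(t\partial_t)^2\phi+(\tr\cK_t-1)t\partial_t\phi&=z\,t^2\Delta_h\phi,
\end{split}\end{align}
with $z=1$. The long wavelength expansion (see \cite{LK}, \cite{DL}) treats $z$ as a small parameter and keeps the asymptotic data fixed. It has the form $h^\circ+\sum_{j\ge1}z^jh_j$, $\phi^\circ+\sum_{j\ge1}z^j\phi_j$, where each term is obtained from the preceding ones by integrations in $t$.

\begin{theorem}\label{thm-Convergence}
A solution with a Fuchsian singularity is determined near $t=0$ by its asymptotic data. Near each point of $\Sigma$ and for small $t$,
$$h=h^\circ+\sum_{j=1}^\infty h_j,\qquad \phi=\phi^\circ+\sum_{j=1}^\infty\phi_j,\qquad
|(h^\circ)^{-1}h_j|+|\phi_j|\le C2^{-j}t^\alpha,$$
for some positive constants $C$ and $\alpha$.
\end{theorem}

Hence the solutions in Theorems \ref{thm-Analyticity} and \ref{thm-Open} are exactly those of \cite{AR} and \cite{DHRW}. Once analytic asymptotic data are available, the convergence is an application of the Fuchsian method, as in \cite{KR} and \cite{DHRW}. What is new is that the Cauchy problem produces such data.

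The proof has two parts. First, we estimate all spatial derivatives up to the singularity and show that the radius of analyticity stays bounded from below. Only finitely many derivatives of the data, on a single hypersurface, enter the hypothesis of this estimate. Second, we extract the asymptotic data and identify the solution by the uniqueness for a Fuchsian system. Han and Jiang \cite{HJ} used such a two-part argument for minimal graphs in the hyperbolic space, where the tangential estimates come from the maximum principle.

In the first part, we use the transported frame, the structure functions, and the interpolation between low and high norms of \cite{FRS}. We replace the constant mean curvature gauge by harmonic slicing, whose hyperbolicity goes back to \cite{CBR}. The weighted sums of Sobolev norms with a decreasing radius follow \cite{AM}, and the analyticity in time comes from the parameter trick of \cite{Angenent}. In the second part, the block frames and the weights for off-diagonal components follow \cite{AR} and \cite{DHRW}. Sharp asymptotics in the smooth case with distinct eigenvalues were derived in \cite{FGR}.

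The paper is arranged as follows. Section \ref{sec-Equations} contains the equations and Section \ref{sec-Uniform} the main estimate. In Section \ref{sec-Gaussian}, we construct Gaussian coordinates based on the singularity. In Section \ref{sec-Data}, we obtain the asymptotic data. Theorem \ref{thm-Convergence} is proved in Section \ref{sec-Convergence}, and Theorems \ref{thm-Analyticity} and \ref{thm-Open} in Section \ref{sec-Global}.

\section{The Equations in an Orthonormal Frame}\label{sec-Equations}

In this section, we write \eqref{eq-Einstein} as a first order system. Let $g=-N^2d\tau^2+h$, where $\tau$ increases toward the past. Then $k=-(2N)^{-1}\partial_\tau h$, and the Einstein equations are
$$\partial_\tau(h^{-1}k)=Nh^{-1}(\Ric_h+\theta k-d\phi\otimes d\phi)-h^{-1}\nabla^2N,$$
together with the constraints
\begin{equation}\label{eq-Constraints}
R_h+\theta^2-|k|^2=(\nu\phi)^2+|d\phi|_h^2,\qquad \operatorname{div}_hk-d\theta=(\nu\phi)\,d\phi.
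\end{equation}
For an $h$-orthonormal frame $\{e_I\}$, set $E_I=Ne_I=E_I^j\partial_j$ and
\begin{gather*}
K_{IJ}=Nk(e_I,e_J),\qquad \pi=\partial_\tau\phi,\qquad \omega=-\partial_\tau\log N,\\
[E_I,E_J]=c_{IJB}E_B,\qquad a_I=E_I\log N,\qquad \psi_I=E_I\phi.
\end{gather*}
We group the unknowns as
$$P=(K,\pi),\qquad W=(c,a,\psi),\qquad Z=(E,W),\qquad U=(P,W).$$
The frame is {\it transported} if $\partial_\tau e_I=K_{IJ}e_J$. This equation preserves orthonormality. For a transported frame and $L=K-\omega\Id$, we have
\begin{align}
\partial_\tau E_I&=L_{IJ}E_J,\label{eq-E}\\
\partial_\tau c_{IJB}&=L_{IA}c_{AJB}+L_{JA}c_{IAB}-L_{BA}c_{IJA}+E_IL_{JB}-E_JL_{IB},\label{eq-c}\\
\partial_\tau a_I&=L_{IJ}a_J-E_I\omega,\qquad \partial_\tau\psi_I=L_{IJ}\psi_J+E_I\pi,\label{eq-psi}\\
\partial_\tau K_{IJ}&=(\tr K-\omega)K_{IJ}+\cR_{IJ},\qquad \partial_\tau\pi=(\tr K-\omega)\pi+\cS,\label{eq-K}
\end{align}
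where
$$\cR_{IJ}=N^2\Ric_h(e_I,e_J)-N\nabla^2N(e_I,e_J)-\psi_I\psi_J,\qquad \cS=N^2\Delta_h\phi+a_I\psi_I.$$
Here \eqref{eq-c} and \eqref{eq-psi} follow from \eqref{eq-E} and the definitions, and \eqref{eq-K} from the evolution equations for $k$ and $\phi$.

We write $*$ for a bilinear expression whose coefficients depend only on $n$. Set
$$\Gamma_{IJB}=Nh(\nabla_{e_I}e_J,e_B),\qquad V_J=\Gamma_{AJA}+a_J.$$
By the Koszul formula,
$$2\Gamma_{IJB}=\tilde c_{IJB}-\tilde c_{JBI}+\tilde c_{BIJ},\qquad \tilde c_{IJB}=c_{IJB}-a_I\delta_{JB}+a_J\delta_{IB}.$$
Hence $W\mapsto(\Gamma,V,\psi)$ is a constant linear isomorphism. The formula for the curvature in a frame gives
\begin{equation}\label{eq-Ricci}
\cR_{IJ}=E_A\Gamma_{IJA}-E_IV_J+W*W,\qquad \cS=E_I\psi_I+W*W.
\end{equation}

The {\it harmonic gauge} is defined by $\omega=\tr K$. Equivalently, $N/\sqrt{\det h}$ is independent of $\tau$, or $\Box_g\tau=0$. In this gauge, \eqref{eq-E}--\eqref{eq-K} form the closed system
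\begin{equation}\label{eq-ODE}
\partial_\tau P=E*\partial W+W*W,\quad \partial_\tau E=L(P)E,\quad \partial_\tau W=\cL(P)W+E*\partial P.
\end{equation}
The operators $L(P)$ and $\cL(P)$ are linear in $K$ and symmetric for the Euclidean inner products. Since $c_{IJB}$ is skew in $I,J$, all their eigenvalues have the form
\begin{equation}\label{eq-Eigenvalues}
p_I+p_J-p_B-\tr K\quad\text{with }I\ne J,
\end{equation}
where $p_I$ are the eigenvalues of $K$.

\begin{lemma}\label{lemma-Symmetric}
A solution of \eqref{eq-Einstein} in the harmonic gauge satisfies
\begin{equation}\label{eq-Symmetric}
\partial_\tau U=\mathcal A^IE_IU+P*W+W*W,
\end{equation}
where the constant matrices $\mathcal A^I$ are symmetric with respect to the quadratic form
$|K|^2+\pi^2+\frac12|\Gamma|^2+|V|^2+|\psi|^2$.
\end{lemma}

\begin{proof}
We use $\equiv$ for equality modulo $P*W+W*W$. By \eqref{eq-c} and \eqref{eq-psi}, $\partial_\tau\tilde c_{IJB}\equiv E_IK_{JB}-E_JK_{IB}$. Hence
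$$\partial_\tau\Gamma_{IJB}\equiv E_BK_{IJ}-E_JK_{IB},\qquad
\partial_\tau V_J\equiv E_IK_{IJ}-2E_J\tr K.$$
The second constraint in \eqref{eq-Constraints} reads $E_IK_{IJ}\equiv E_J\tr K$. Thus $\partial_\tau V_J\equiv-E_IK_{IJ}$. The remaining principal parts are given by \eqref{eq-psi} and \eqref{eq-Ricci}. As $\Gamma_{IJB}$ is skew in $J,B$, the bilinear form of $\xi_I\mathcal A^I$ is
$$\xi_A(K_{IJ}\Gamma'_{IJA}+\Gamma_{IJA}K'_{IJ})-\xi_I(K_{IJ}V'_J+V_JK'_{IJ})+\xi_I(\pi\psi'_I+\psi_I\pi'),$$
which is symmetric.
\end{proof}

\section{The Uniform Analyticity}\label{sec-Uniform}

In this section, we prove that the radius of analyticity does not tend to zero at the singularity.

Fix a point $x_0$. We write $f\in\cO$ if $f(\tau,x)$ is analytic for large $\tau$, is holomorphic in $x$ in a complex neighborhood of $x_0$ independent of $\tau$, and is $O(e^{-\alpha\tau})$ there for some $\alpha>0$. We write $f\in\cOs$ if, in addition, $f$ extends holomorphically to large $\tau$ in a sector about the positive real axis, with a bound $O(e^{-\alpha\operatorname{Re}\tau})$. Both classes are closed under products, $\partial_x$, multiplication by $\tau$, and $\int_\tau^\infty$. The class $\cOs$ is also closed under $\partial_\tau$.

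Given initial data with $\theta>0$ and an orthonormal frame, we define the initial values of $P$ and $Z$ by taking $N=1/\theta$. Then $\tr K=1$ initially.

\begin{theorem}\label{thm-Uniform}
For any $\sigma\in(0,1)$, there exists an integer $m=m(n,\sigma)$, and for any $\Lambda\ge1$ there exists $\delta=\delta(n,\sigma,\Lambda)>0$, with the following property. Let the initial data and the frame be analytic near $\bar B_3\subset\mathbb R^n$, with $\theta>0$. Assume, in $\bar B_3$,
\begin{equation}\label{eq-Hypothesis}
p_I+p_J-p_B<1-\sigma\ \ (I\ne J),\qquad \|P\|_{C^m}<\Lambda,\qquad \|Z\|_{C^m}<\delta.
\end{equation}
Then the solution in the harmonic gauge exists and is analytic on $[0,\infty)\times\bar B_1$. Moreover, there is an analytic $P_\infty=(K_\infty,\pi_\infty)$ such that $\omega_\infty=\tr K_\infty>0$, $K_\infty/\omega_\infty$ is subcritical, and, near each point of $\bar B_1$,
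$$P-P_\infty\in\cOs,\qquad Z\in\cOs.$$
\end{theorem}

\begin{proof}
We denote by $C_0$ constants depending only on $n$, and by $C$ constants depending only on $n,\sigma,\Lambda$. Set $\kappa=\sigma/20$. We will choose, in this order, $A_0=A_0(n)$, $\eta_0=\eta_0(n,\sigma)$, $m$, $\delta$, and finally a radius $\rho_0$.

{\it Step 1. The setup.} We consider at once all the solutions with initial lapse $\lambda/\theta$, where $\lambda=1+x^0/6$ and $|x^0|\le3$. Their initial values are $\lambda P$ and $\lambda Z$. We regard $x^0$ as an additional space variable, and denote by $\mathbb B_r$ the balls in $\mathbb R^{n+1}$. The equations \eqref{eq-ODE} and \eqref{eq-Symmetric} are unchanged. For a short time, these solutions exist by the Cauchy--Kovalevskaya theorem and the propagation of the constraints.

By \eqref{eq-Eigenvalues}, we have initially
\begin{equation}\label{eq-Negative}
L(P)\le-10\kappa,\qquad \cL(P)\le-10\kappa.
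\end{equation}
For $\lambda=1$, the eigenvalues of $K$ lie in $[2-n,1]$, and the first constraint gives $\pi^2\le1+C_0\delta^2$. Hence $|P|\le C_0$ initially.

Set
$$r(\tau)=2+e^{-\kappa\tau},\qquad \rho(\tau)=\rho_0\exp(e^{-\kappa\tau}-1),\qquad \rho_\beta=\frac{\rho^{|\beta|}}{\beta!}.$$
Fix an integer $q\ge0$. No constant will depend on $q$. With all norms taken over $\mathbb B_{r(\tau)}$, define
$$[u]_0=\sum_{|\beta|\le q}\rho_\beta\|\partial^\beta u\|_{L^\infty},\quad
[u]_1=\sum_{|\beta|\le q}\rho_\beta\|\partial^\beta u\|_{C^1},\quad
[u]_*=\sum_{|\beta|\le q}\rho_\beta\|\partial^\beta u\|_{H^m}.$$
For the $H^m$-norm of $U$, we use the quadratic form in Lemma \ref{lemma-Symmetric}. By the Leibniz rule, Lemma \ref{lemma-Calculus} and the H\"older inequality, scalar functions satisfy $[uv]_0\le[u]_0[v]_0$ and
\begin{equation}\label{eq-Product}
[uv]_*\le2[u]_0[v]_*+C[v]_0[u]_*,\qquad [u]_1\le C[u]_0^{1-b}[u]_*^{b},
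\end{equation}
where $b=(m-\frac{n+1}2)^{-1}$. It is important that the first coefficient in \eqref{eq-Product} does not depend on $m$. We take $m$ so large that
\begin{equation}\label{eq-Choice-m}
0<b\le\tfrac14,\qquad b(A_0+7\kappa)\le\kappa.
\end{equation}
We take $\delta\le\eta_0\le1$. Since the data are analytic, we can choose $\rho_0>0$ so that, at $\tau=0$,
\begin{equation}\label{eq-Choice-rho}
\sum_{\beta\ne0}\rho_\beta\big(\|\partial^\beta(P,Z)\|_{L^\infty}+\|\partial^\beta(P,Z)\|_{H^m}\big)\le\delta.
\end{equation}
This is the only place where the analytic norm of the data enters. Set
$$\cE=[U]_*+\delta^{-1/2}e^{\kappa\tau}[E]_*.$$
Then $[Z]_0(0)\le C\delta$ and $\cE(0)\le C_1$, for some $C_1=C_1(n,\sigma,\Lambda)$.

Suppose the solution is analytic near $\{0\le\tau\le T,\ |(x^0,x)|\le r(\tau)\}$. We claim that, on $[0,T]$,
\begin{equation}\label{eq-Bootstrap}
[P-P(0)]_0\le\eta_0,\qquad [Z]_0\le\delta^{1/2}e^{-7\kappa\tau},\qquad \cE\le2C_1e^{A_0\tau}.
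\end{equation}
These inequalities are strict at $\tau=0$, and all quantities are continuous. So we assume them on a subinterval $[0,T']$ and show that they are strict there. Note that they imply $[P]_0\le C_0$ and, by \eqref{eq-Product} and \eqref{eq-Choice-m},
\begin{equation}\label{eq-C1}
[P]_1\le Ce^{\kappa\tau},\qquad [Z]_1\le C\delta^{3/8}e^{-6\kappa\tau}.
\end{equation}

{\it Step 2. The low norms.} Apply $\partial^\beta$ to the last equation of \eqref{eq-ODE}, and keep $\cL(P)\partial^\beta W$ on the left. By \eqref{eq-Negative} and \eqref{eq-Bootstrap}, $\cL(P)\le-\mu$, where $\mu=10\kappa-C_0\eta_0$. The terms in which $\cL(P)$ is differentiated contribute at most $C_0\eta_0[W]_0$ to the weighted sum, by \eqref{eq-Choice-rho} and \eqref{eq-Bootstrap}. We integrate at each fixed point and sum over $\beta$. As $r$ and $\rho$ decrease, we get
$$e^{\mu\tau}[W]_0\le[W]_0(0)+\int_0^\tau e^{\mu\tau'}\big(C_0\eta_0[W]_0+C_0[E]_0[P]_1\big)d\tau'.$$
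The same inequality holds for $E$, without the last term. Fix $\eta_0$ so that $2C_0\eta_0\le\kappa$. The Gronwall inequality and \eqref{eq-C1} then give successively
\begin{equation}\label{eq-Low}
[E]_0\le C\delta e^{-9\kappa\tau},\qquad [W]_0\le C\delta e^{-8\kappa\tau}.
\end{equation}
By the first equation of \eqref{eq-ODE},
\begin{equation}\label{eq-LowP}
[\partial_\tau P]_0\le C[Z]_1^2\le C\delta^{3/4}e^{-12\kappa\tau}.
\end{equation}
Hence the first two inequalities in \eqref{eq-Bootstrap} are strict if $\delta$ is small.

{\it Step 3. The high norm.} By \eqref{eq-Symmetric}, $u=\partial^\beta U$ satisfies
$$\partial_\tau u-\mathcal A^IE_Iu=f_\beta+\partial^\beta(P*W+W*W),$$
where
$$f_\beta=\sum_{0\ne\gamma\le\beta}\binom\beta\gamma\mathcal A^I(\partial^\gamma E_I^j)\,\partial_j\partial^{\beta-\gamma}U.$$
We perform the $H^m$ energy estimate on $\mathbb B_{r(\tau)}$. The boundary terms are nonpositive, since $r'+C_0\|E\|_{L^\infty}\le0$ by \eqref{eq-Low}, for $\delta$ small. With \eqref{eq-A2}, we obtain
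\begin{align*}
\frac d{d\tau}\|u\|_{H^m}&\le C\big(\|E\|_{C^1}\|u\|_{H^m}+\|E\|_{H^m}\|u\|_{C^1}\big)\\
&\qquad+\|f_\beta\|_{H^m}+\|\partial^\beta(P*W+W*W)\|_{H^m}.
\end{align*}
The term $f_\beta$ has one derivative too many. To control it, set
$$D=\sum_{|\beta|\le q}|\beta|\rho_\beta\|\partial^\beta U\|_{H^m}
=\rho\sum_{|\beta|\le q-1}\sum_j\rho_\beta\|\partial_j\partial^\beta U\|_{H^m}.$$
We have $\sum_{0<|\gamma|\le q}\rho_\gamma\|\partial^\gamma E\|_{L^\infty}\le C_0\rho[E]_1$. Therefore, by \eqref{eq-A1},
$$\sum_{|\beta|\le q}\rho_\beta\|f_\beta\|_{H^m}\le C[E]_1D+C[E]_*[U]_1.$$
On the other hand, differentiating the weights $\rho_\beta$ produces $-\kappa e^{-\kappa\tau}D$. This absorbs $C[E]_1D$, by \eqref{eq-C1}, if $\delta$ is small. Using \eqref{eq-Product} for the quadratic terms, we conclude
$$\frac d{d\tau}[U]_*\le C_0[P]_0[U]_*+C[Z]_1[U]_*+C[U]_1[E]_*.$$
The second equation of \eqref{eq-ODE} and \eqref{eq-Product} give
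$$\frac d{d\tau}[E]_*\le C_0[P]_0[E]_*+C[E]_0[U]_*.$$
By \eqref{eq-C1} and \eqref{eq-Low}, it follows that
$$\frac{d\cE}{d\tau}\le C_0\cE+C\big([Z]_1+\delta^{1/2}e^{-\kappa\tau}[U]_1+\delta^{-1/2}e^{\kappa\tau}[E]_0\big)\cE
\le(C_0+C\delta^{3/8})\cE.$$
Define $A_0=C_0+1$, with this $C_0$. It depends only on $n$, as required in \eqref{eq-Choice-m}. For $\delta$ small, we get $\cE\le C_1e^{A_0\tau}$. This proves \eqref{eq-Bootstrap}.

{\it Step 4. The continuation.} Let $q\to\infty$. Since $\rho\ge\rho_0/e$, the functions $P$ and $Z$ extend holomorphically to a complex neighborhood of $\bar{\mathbb B}_{r(\tau)}$ of fixed width, and the bounds \eqref{eq-Low} and \eqref{eq-LowP} hold there. The Cauchy--Kovalevskaya theorem, applied to \eqref{eq-ODE}, then extends the solution by a time interval of fixed length. We recover $N$ and $\phi$ by integration, and $E$ stays invertible by \eqref{eq-E}. The definitions of $W$ and the Einstein equations persist by analytic continuation. Hence the solution exists for all $\tau\ge0$.

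By \eqref{eq-LowP}, $P$ converges exponentially to a holomorphic limit $P_\infty$, and $\cL(P_\infty)\le-9\kappa$ at real points. In particular, each eigenvalue of $K_\infty$ is less than $\omega_\infty$. Summing, we get $\omega_\infty>0$, and then $K_\infty/\omega_\infty$ is subcritical.

Last, denote by $(P,Z)_\lambda$ the solution with parameter $\lambda$. All terms on the right of \eqref{eq-ODE} are quadratic. So, by uniqueness,
$$(P,Z)_\lambda(\tau,x)=\lambda\,(P,Z)_1(\lambda\tau,x)\quad\text{for real $\lambda$ near }1.$$
The left side is holomorphic in a fixed disc $|\lambda-1|<\rho_1$. Thus $(P,Z)_1$ extends to the disc of radius $\rho_1\tau$ about each $\tau>0$, with the same exponential bounds. These extensions agree on overlaps, and the discs cover a sector.
\end{proof}

\section{The Gaussian Coordinates}\label{sec-Gaussian}

In this section, we replace the harmonic time by the proper time measured from the singularity.

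We will use the theorem of Kichenassamy and Rendall \cite{KR}, in the form given in Theorem 4.2, Remark 4.2 and Lemma 4.3 of \cite{AR}. {\it Let $\mathsf A(x)$ be holomorphic near $x_0$, with eigenvalues of positive real part. Let $f(t,x,w,w')$ be analytic for $t>0$, and be holomorphic in $(x,w,w')$ and $O(t^\alpha)$ in a fixed neighborhood of $(x_0,0,0)$, for some $\alpha>0$. Then $t\partial_tw+\mathsf Aw=f(t,x,w,\partial_xw)$ has, near $(0,x_0)$, a unique solution which is holomorphic in $x$ and tends to zero as $t\to0$. It is analytic for $t>0$.}

\begin{lemma}\label{lemma-Fuchsian}
Let $\mathsf A(x)$ be holomorphic near $x_0$, and let the eigenvalues of $\mathsf A(x_0)$ have nonnegative real parts. Assume $f(\tau,x,w,w')\in\cO$ near $(x_0,0,0)$. Then
$$\partial_\tau w=\mathsf A(x)w+f(\tau,x,w,\partial_xw)$$
has a solution $w\in\cO$, which is unique for large $\tau$ and $x$ near $x_0$. If $f\in\cOs$, then $w\in\cOs$.
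\end{lemma}

\begin{proof}
Apply the theorem to $e^{\alpha'\tau}w$, with $t=e^{-\tau}$ and any small $\alpha'>0$. For the last assertion, solve $\partial_\tau w=\lambda\mathsf Aw+\lambda f(\lambda\tau,x,w,\partial_xw)$, with $\lambda$ as an additional variable near $1$. For real $\lambda$, the solution is $w(\lambda\tau,x)$ by uniqueness. We conclude as in Step 4 above.
\end{proof}

For a metric $g=-dt^2+h(t,y)$, we use Section \ref{sec-Equations} with $s=-\log t$ in place of $\tau$. Then $N=t$, $\omega=1$ and $a=0$. We say that {\it Condition (G)} holds near $y_0$ if there is an orthonormal frame, analytic and holomorphic in $y$ in a fixed neighborhood of $y_0$, such that
\begin{equation}\label{eq-G}
\partial_sE_I=(K^\infty-\Id+\cO)_{IJ}E_J,\qquad \partial_s\phi=\pi^\infty+\cO,\qquad Z\in\cO,
\end{equation}
where $K^\infty(y)$ and $\pi^\infty(y)$ are analytic and $K^\infty$ is symmetric and subcritical. The frame need not be transported.

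\begin{theorem}\label{thm-Gaussian}
Under the conclusions of Theorem \ref{thm-Uniform}, near each point of $\bar B_1$ and for large $\tau$, there are analytic coordinates $(t,y)$ with
$$t=N(\omega_\infty^{-1}+\cOs),\qquad y=x+\cOs,$$
in which $g=-dt^2+h(t,y)$ and Condition (G) holds. These properties determine $t$ and $y$ uniquely.
\end{theorem}

\begin{proof}
Write $t=Nu$ and $\xi_I=E_Iu+a_Iu$. The equation $g(\nabla t,\nabla t)=-1$, with $\partial_\tau t<0$, becomes
$$\partial_\tau u=\omega u-\sqrt{1+|\xi|^2}.$$
For $w=u-\omega_\infty^{-1}$, it has the form in Lemma \ref{lemma-Fuchsian}, with $\mathsf A=\omega_\infty$ and $f\in\cOs$. Hence it has a unique solution $w\in\cOs$, and then $\xi\in\cOs$. Next, the equation $g(\nabla t,\nabla y^j)=0$ is
$$\partial_\tau y^j=-(1+|\xi|^2)^{-1/2}\xi_IE_Iy^j.$$
Lemma \ref{lemma-Fuchsian}, with $\mathsf A=0$, gives a unique solution $y=x+\cOs$. Both solutions are real at real points, by uniqueness.

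Since $\partial_\tau\log N=-\omega_\infty+\cOs$, we have
$$s=-\log t=\omega_\infty(x)\tau+s_0(x)+\cOs,$$
for an analytic function $s_0$. For complex $x$ near $x_0$, the argument of $\omega_\infty(x)$ is small. Hence the substitution $\tilde s=\omega_\infty\tau+s_0$ preserves the class $\cOs$. The map $(\tilde s,x)\mapsto(s,y)$ is the identity plus a term in $\cOs$, and by the contraction principle so is its inverse. Therefore, $(t,y)$ are Gaussian coordinates, and functions in $\cOs$ belong to $\cO$ as functions of $(s,y)$.

It remains to produce a frame. With $E_0=\partial_\tau$ and $\zeta=\sqrt{1+|\xi|^2}$, set
$$F_0=u(\zeta E_0+\xi_IE_I),\qquad F_I=u\Big(E_I+\xi_IE_0+\frac{\xi_I\xi_J}{1+\zeta}E_J\Big).$$
This frame is $u$ times a Lorentz boost of $\{E_0,E_I\}$. It is orthonormal for $t^{-2}g$, and $F_0=t\nabla t=\partial_s$. Hence the $F_I$ are tangent to the level sets of $t$. The matrix expressing the new frame in the old one is $\omega_\infty^{-1}\Id+\cOs$, and its derivatives along $E_0$ and $E_I$ belong to $\cOs$. Since $[E_0,E_I]=L_{IJ}E_J$ and $c\in\cOs$, we get
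$$[F_0,F_I]=(\omega_\infty^{-1}K_\infty-\Id+\cOs)_{IJ}F_J,\qquad [F_I,F_J]=(\cOs)_{IJB}F_B.$$
Moreover, $F_Iy^j$ and $F_I\phi$ belong to $\cOs$, and $F_0\phi=\pi_\infty/\omega_\infty+\cOs$. This is \eqref{eq-G}, with $K^\infty=K_\infty/\omega_\infty$ and $\pi^\infty=\pi_\infty/\omega_\infty$.
\end{proof}

\section{The Analyticity of Asymptotic Data}\label{sec-Data}

In this section, we show that Condition (G) is equivalent to \eqref{eq-Fuchsian}. The main point is to improve the decay of the off-diagonal components of $K$ until the rescaled frame converges.

Fix $y_0$, and let $p_I$ be the eigenvalues of $K^\infty(y_0)$. The spectral projections of $K^\infty(y)$ associated with the distinct values among the $p_I$ are analytic near $y_0$. After an analytic rotation independent of $s$, which preserves \eqref{eq-G}, we may assume
$$K^\infty(y_0)=\operatorname{diag}(p_I),\qquad K^\infty_{IJ}(y)=0\quad\text{if }p_I\ne p_J.$$
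For $I\ne J$, set
$$\ell_I=1-p_I,\qquad \ell_{IJB}=1+p_B-p_I-p_J,\qquad \sigma_0=\min\ell_{IJB}>0.$$
Note that $\ell_I=\ell_{IJJ}\ge\sigma_0$.

We say that $f$ has {\it rate} $\mu$ if, for each $\eta>0$, $f$ is holomorphic in $y$ and $O(e^{-(\mu-\eta)s})$ in some complex neighborhood of $y_0$. Rates add under multiplication and are preserved by $\partial_y$. Positive rates are preserved by $\int_s^\infty$. The nonzero entries in the $I$-th row of $t^{\pm K^\infty}$ have rate $\pm p_I$.

Denote by $\cW_\mu$ the matrices whose $(I,J)$-entry has rate $|p_I-p_J|+\mu$. Then $\cW_\mu\cW_{\mu'}\subset\cW_{\mu+\mu'}$. Conjugation by $t^{\pm K^\infty}$ takes $\cW_\mu$ to matrices all of whose entries have rate $\mu$.

\begin{lemma}\label{lemma-Ricci}
Let $\vartheta\in[0,1]$ and $\mu(\ell)=(1-\vartheta)\sigma_0+\vartheta\ell$. Assume that $E_I^j$ and $\psi_I$ have rate $\mu(\ell_I)$, and that $c_{IJB}$ has rate $\mu(\ell_{IJB})$. Then $\cR_{IJ}$ has rate $2\sigma_0+\vartheta|p_I-p_J|$, and $\cS$ has rate $2\sigma_0$.
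\end{lemma}

\begin{proof}
Let $v_A$ stand for $\psi_A$, for $c_{ABB}$, or for the operator $E_A$. To each we attach the number $\ell_A$, and to $c_{IJB}$ the number $\ell_{IJB}$. Since $a=0$, $\cR_{IJ}$ is a linear combination of contractions of two such factors with free indices $I,J$. Up to signs and the exchange of $I$ and $J$, the possible terms and the sums of their attached numbers are as follows:
$$\begin{array}{ll}
v_Iv_J,\ \ v_Ac_{IJA},\ \ c_{IAB}c_{JBA}:&2\ell_I+p_I-p_J=2\ell_J+p_J-p_I,\\
v_Ac_{AJI},\ \ c_{ABI}c_{JAB}:&2\ell_A+p_I-p_J=2\ell_{AJI}+p_J-p_I,\\
c_{IAB}c_{JAB}:&2\ell_{IAB}+p_I-p_J=2\ell_{JAB}+p_J-p_I,\\
c_{ABI}c_{ABJ}:&2\ell_{ABJ}+p_I-p_J=2\ell_{ABI}+p_J-p_I.
\end{array}$$
For a nonzero term, the first two indices of each $\ell$ with three indices are distinct. So each sum is at least $2\sigma_0+|p_I-p_J|$, and the assertion for $\cR$ follows. Each term of $\cS$ has two factors of rate $\sigma_0$.
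\end{proof}

\begin{lemma}\label{lemma-ODE}
Let $w=(w_i)$ be holomorphic in $y$ and solve $\partial_sw=(-\mathsf D(y)+\mathsf B)w+f$. Assume $\mathsf D(y_0)=\operatorname{diag}(\ell_i)$, and $\mathsf D_{ij}(y)=0$ if $\ell_i\ne\ell_j$. Let $\mu_i=\mu(\ell_i)\le\ell_i$. If $\mathsf B_{ij}$ has rate $|\mu_i-\mu_j|+\alpha$, with $\alpha>0$, and $f_i$ has rate $\mu_i$, then $w_i$ has rate $\mu_i$.
\end{lemma}

\begin{proof}
Set $\tilde w_i=e^{(\mu_i-\eta)s}w_i$. In a small neighborhood of $y_0$, we have $|\mathsf D-\mathsf D(y_0)|\le\eta/2$ and
$$\partial_s|\tilde w|\le(-\eta/2+Ce^{-\alpha s/2})|\tilde w|+Ce^{-\eta s/2}.$$
Hence $\tilde w$ is bounded.
\end{proof}

\begin{theorem}\label{thm-Data}
Let a solution of \eqref{eq-Einstein} satisfy Condition (G) near $y_0$. Then \eqref{eq-Fuchsian} holds near $y_0$ for some analytic asymptotic data. Moreover, there are a transported frame and an analytic $\cH$-orthonormal frame $\{X_I\}$, with $\cK X_I=K^\infty_{IJ}X_J$, such that
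\begin{equation}\label{eq-Refined}
E=(\Id+\Theta)\,t^{\Id-K^\infty}X,\qquad \Theta\in\cW_{2\sigma_0},\qquad K-K^\infty\in\cW_{2\sigma_0},
\end{equation}
and $\phi-\phi^\circ$ and $\partial_s(\phi-\phi^\circ)$ have rate $2\sigma_0$.
\end{theorem}

Here a frame is identified with the matrix whose rows are its components.

\begin{proof}
The symmetric part of the matrix in \eqref{eq-G} is $K-\Id$, and its skew part $\Omega$ belongs to $\cO$. Solve $\partial_sR=-R\Omega$ with $R=\Id+\cO$. Then $R$ is orthogonal, and the frame $RE$ is transported and satisfies \eqref{eq-G}. We use this frame. With $\varepsilon=K-K^\infty\in\cO$, \eqref{eq-K} becomes
\begin{equation}\label{eq-epsilon}
\partial_s\varepsilon=(\tr\varepsilon)(K^\infty+\varepsilon)+\cR,\qquad \partial_s\pi=(\tr\varepsilon)\pi+\cS.
\end{equation}

{\it Step 1. We prove $\varepsilon\in\cW_{2\sigma_0}$.} Suppose that, for some $\vartheta\in[0,1]$ and $\alpha>0$,
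\begin{equation}\label{eq-Induction}
\varepsilon_{IJ}\text{ has rate }\vartheta|p_I-p_J|+\alpha.
\end{equation}
This is true for $\vartheta=0$. Take $\mu$ as in Lemma \ref{lemma-Ricci}. We apply Lemma \ref{lemma-ODE} to \eqref{eq-E}, \eqref{eq-psi} and \eqref{eq-c}, in this order, with $\mathsf D$ the part coming from $K^\infty-\Id$ and $\mathsf B$ the part coming from $\varepsilon$. An entry $\varepsilon_{IA}$ couples components whose numbers $\ell$ differ by $|p_I-p_A|$. So the assumption on $\mathsf B$ holds.

There is no source in \eqref{eq-E}. Hence $E_I^j$ has rate $\mu(\ell_I)$, and so do the source $E_I\pi$ and then $\psi_I$. In \eqref{eq-c}, $K_{JB}$ has rate $\vartheta|p_J-p_B|$. Thus $E_IK_{JB}$ has rate
$$\mu(\ell_I)+\vartheta|p_J-p_B|\ge\mu(\ell_{IJB}),$$
and the same holds for $E_JK_{IB}$. Hence $c_{IJB}$ has rate $\mu(\ell_{IJB})$, and Lemma \ref{lemma-Ricci} applies.

If $p_I\ne p_J$, then $\partial_s\varepsilon_{IJ}=(\tr\varepsilon)\varepsilon_{IJ}+\cR_{IJ}$. Since $\tr\varepsilon$ is integrable and $\varepsilon_{IJ}\to0$, integration from infinity shows that $\varepsilon_{IJ}$ has rate $2\sigma_0+\vartheta|p_I-p_J|$. We may therefore increase $\vartheta$ in \eqref{eq-Induction} by a fixed amount. After finitely many steps, we reach $\vartheta=1$. Then $\cR\in\cW_{2\sigma_0}$, and $\cS$ has rate $2\sigma_0$.

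Next, $\partial_s\tr\varepsilon=(1+\tr\varepsilon)\tr\varepsilon+\tr\cR$. Integrating from infinity, we find that $\tr\varepsilon$ has rate $2\sigma_0$. By \eqref{eq-epsilon}, $\varepsilon\in\cW_{2\sigma_0}$ and $\pi-\pi^\infty$ has rate $2\sigma_0$. Hence, with $\Psi=-\pi^\infty$, there is an analytic $\Phi$ such that $\phi-\Psi\log t-\Phi$ has rate $2\sigma_0$.

{\it Step 2. We prove the convergence of the frame.} Set $Y=t^{K^\infty-\Id}E$. Then
$$\partial_sY=\hat\varepsilon Y,\qquad \hat\varepsilon=t^{K^\infty}\varepsilon\,t^{-K^\infty}.$$
The entry $\hat\varepsilon_{IJ}$ has rate $2\sigma_0+d_{IJ}$, where $d_{IJ}=2\max\{p_I-p_J,0\}$. Hence $Y$ converges to a holomorphic invertible matrix $X$. The matrix $\hat Y=YX^{-1}-\Id$ satisfies
$$\hat Y=-\int_s^\infty\hat\varepsilon\,(\Id+\hat Y)\,ds'.$$
Note that $d_{IJ}\le d_{IA}+d_{AJ}$. So, if every $\hat Y_{IJ}$ has rate $\min\{r,2\sigma_0+d_{IJ}\}$, the same is true with $r+2\sigma_0$ in place of $r$. Starting from $r=0$, we conclude that $\hat Y_{IJ}$ has rate $2\sigma_0+d_{IJ}$. This means that $\Theta=t^{-K^\infty}\hat Y\,t^{K^\infty}$ belongs to $\cW_{2\sigma_0}$, and \eqref{eq-Refined} follows.

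Define $\cH$ by declaring $\{X_I\}$ orthonormal, and set $\cK X_I=K^\infty_{IJ}X_J$. Then $e^\circ=t^{-K^\infty}X$ is orthonormal for $h^\circ$. In the frame $e^\circ$, the matrices of $(h^\circ)^{-1}h$ and $th^{-1}k$ lie in $\Id+\cW_{2\sigma_0}$ and $K^\infty+\cW_{2\sigma_0}$, respectively. Passing to the frame $X$ is a conjugation by $t^{\pm K^\infty}$. This gives \eqref{eq-Fuchsian}.

{\it Step 3. We verify \eqref{eq-AsymptoticConstraints}.} Multiply the first equation of \eqref{eq-Constraints} by $t^2$ and let $t\to0$. We obtain $\tr\cK^2+\Psi^2=1$. With $\mathbf e=t^{-K^\infty}Y$ the matrix of the frame $\{e_I\}$, the second equation of \eqref{eq-Constraints} reads
$$\frac{\partial_j\big(\sqrt{\det h}\,(th^{-1}k)^j_i\big)}{\sqrt{\det h}}+\tr\big(K\,\partial_i\mathbf e\,\mathbf e^{-1}\big)-\partial_i\tr K=(t\partial_t\phi)\,\partial_i\phi.$$
We have $\sqrt{\det h}=t\sqrt{\det\cH}\,(1+\cO)$ and
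\begin{align*}
\tr(K\,\partial_i\mathbf e\,\mathbf e^{-1})&=\tr\big(K\,\partial_i(t^{-K^\infty})\,t^{K^\infty}\big)+\tr\big((K^\infty+\hat\varepsilon)\,\partial_iY\,Y^{-1}\big)\\
&=s\tr(K^\infty\partial_iK^\infty)+\tr(K^\infty\partial_iX\,X^{-1})+\cO.
\end{align*}
Hence
$$(\operatorname{div}_{\cH}\cK)_i+\tfrac12s\,\partial_i\tr\cK^2=\Psi\,\partial_i\Phi-\tfrac12s\,\partial_i\Psi^2+\cO.$$
The terms containing $s$ cancel, and the second identity follows.
\end{proof}

The data do not depend on the choices made, since
\begin{equation}\label{eq-Limits}
\cK=\lim th^{-1}k,\quad \cH=\lim h(t^{-\cK}\cdot,t^{-\cK}\cdot),\quad \Psi=\lim t\partial_t\phi,\quad \Phi=\lim(\phi-\Psi\log t).
\end{equation}
We now prove the converse of Theorem \ref{thm-Data}.

\begin{lemma}\label{lemma-Converse}
If \eqref{eq-Fuchsian} holds near $y_0$, then so does Condition (G).
\end{lemma}

\begin{proof}
Take an analytic $\cH$-orthonormal frame $X$ in which the matrix $K^\infty$ of $\cK$ has the block form above. Set $e^\circ=t^{-K^\infty}X$ and
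$$G_{IJ}=h(e_I^\circ,e_J^\circ),\qquad S_{IJ}=tk(e_I^\circ,e_J^\circ).$$
In the frame $e^\circ$, the matrices of $(h^\circ)^{-1}h$ and $th^{-1}k$ are $G$ and $G^{-1}S$. By \eqref{eq-Fuchsian}, the $(I,J)$-entries of $G-\Id$ and $G^{-1}S-K^\infty$ have rate $\alpha+p_I-p_J$. Hence so do those of $S-K^\infty$. As $G$ and $S$ are symmetric, $G-\Id$ and $S-K^\infty$ belong to $\cW_\alpha$. By the binomial series, $G^{\pm1/2}-\Id\in\cW_{\alpha/2}$. Moreover,
$$\partial_sG=K^\infty G+GK^\infty-2S\in\cO.$$
Therefore the orthonormal frame $e=G^{-1/2}e^\circ$ satisfies the first relation of \eqref{eq-G}. The second is part of \eqref{eq-Fuchsian}.

For the third, we make an observation which will be used again. {\it Let $E=(\Id+\Theta)t^{\Id-K^\infty}X$, with $(\Id+\Theta)^{\pm1}\in\cW_0$, and let $\phi$ have rate $0$. Then $E_I^j$ and $\psi_I$ have rate $\ell_I$, and $c_{IJB}$ has rate $\ell_{IJB}$.} Indeed, $E_I^j$ has rate $\ell_I$, and the $B$-th element of the dual coframe has rate $-\ell_B$. Applying the latter to $[E_I,E_J]$, we get the rate $\ell_I+\ell_J-\ell_B=\ell_{IJB}$. Hence $Z\in\cO$.
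\end{proof}

\section{The Convergence of Expansions}\label{sec-Convergence}

In this section, we put \eqref{eq-Gaussian} in Fuchsian form and treat $z$ as a complex variable.

\begin{proof}[Proof of Theorem \ref{thm-Convergence}]
Fix $y_0$. By Lemma \ref{lemma-Converse}, Theorem \ref{thm-Data} and \eqref{eq-Limits}, the solution has the form \eqref{eq-Refined}, with the given asymptotic data. Set $\chi=\phi-\phi^\circ$ and $\varpi=\partial_s\chi$. In terms of $\Theta,\varepsilon,\chi,\varpi$, the system \eqref{eq-Gaussian} is
\begin{align}\label{eq-System}\begin{split}
\partial_s\Theta&=[K^\infty,\Theta]+\varepsilon(\Id+\Theta),\qquad \partial_s\chi=\varpi,\\
\partial_s\varepsilon&=(\tr\varepsilon)(K^\infty+\varepsilon)+z\cR,\qquad
\partial_s\varpi=(\tr\varepsilon)(\pi^\infty+\varpi)+z\cS.
\end{split}\end{align}
Here $\cR$ and $\cS$ are computed from the frame in \eqref{eq-Refined} and from $\phi^\circ+\chi$. Introduce
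$$\tilde\Theta_{IJ}=e^{|p_I-p_J|s}\Theta_{IJ},\qquad \tilde\varepsilon_{IJ}=e^{(|p_I-p_J|+\sigma_0)s}\varepsilon_{IJ},\qquad \tilde\varpi=e^{\sigma_0s}\varpi.$$
We also introduce unknowns $\Theta'$ and $\chi'$ representing $\partial_y\tilde\Theta$ and $\partial_y\chi$. Their equations are obtained by differentiating those of $\tilde\Theta$ and $\chi$. In $\cR$ and $\cS$, we replace the second derivatives of $\tilde\Theta$ and $\chi$ by first derivatives of $\Theta'$ and $\chi'$, and we symmetrize $\cR$.

Let $w$ be the collection of these unknowns, and let $\mathsf M$ multiply the $(I,J)$-entry of a matrix by $|p_I-p_J|$. We obtain
\begin{equation}\label{eq-FuchsianSystem}
\partial_sw=\mathsf A(y)w+f(s,y,z,w,\partial_yw),
\end{equation}
where the linear part $\mathsf Aw$ is given by
\begin{align*}
\tilde\varepsilon&:\ (\mathsf M+\sigma_0)\tilde\varepsilon+(\tr\tilde\varepsilon)K^\infty,&
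\tilde\varpi&:\ \sigma_0\tilde\varpi+(\tr\tilde\varepsilon)\pi^\infty,\\
\tilde\Theta&:\ \mathsf M\tilde\Theta+[K^\infty,\tilde\Theta],&
\Theta'&:\ \mathsf M\Theta'+[K^\infty,\Theta']+[\partial_yK^\infty,\tilde\Theta],
\end{align*}
and by zero for $\chi$ and $\chi'$. The eigenvalues of $\mathsf A(y_0)$ are among the nonnegative numbers
$$0,\quad 1+\sigma_0,\quad |p_I-p_J|+\sigma_0,\quad |p_I-p_J|+p_I-p_J.$$

We check that $f\in\cO$ for $z$ bounded and $(w,\partial_yw)$ small. The terms not containing $\cR$ or $\cS$ have a factor $e^{-\sigma_0s}$, and their remaining coefficients are bounded, by the triangle inequality for $|p_I-p_J|$. The terms $\cR$ and $\cS$ are polynomials in $(\Id+\Theta)^{-1}$ and the $2$-jets of $\Theta$ and $\chi$. The matrix $(\Id+\Theta)^{-1}$ and the jets of $\Theta$ are bounded in $\cW_0$. The observation in the proof of Lemma \ref{lemma-Converse}, and Lemma \ref{lemma-Ricci} with $\vartheta=1$, use only these bounds. So $\cR\in\cW_{2\sigma_0}$ and $\cS$ has rate $2\sigma_0$, uniformly in $(w,\partial_yw)$. After multiplication by the weights, they have rate $\sigma_0$.

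Apply Lemma \ref{lemma-Fuchsian} in the variables $(y,z)$, near $(y_0,z_0)$, for each $|z_0|\le2$. By uniqueness and compactness, we obtain one solution $w\in\cO$ which is holomorphic for $y$ near $y_0$ and $z$ near $\{|z|\le2\}$. The differences $\Theta'-\partial_y\tilde\Theta$ and $\chi'-\partial_y\chi$ solve homogeneous equations of the same type, and hence vanish. Thus we have solved \eqref{eq-System}.

For $z=0$, the solution is $w=0$. For $z=1$, the given solution belongs to $\cO$ by Theorem \ref{thm-Data}, and hence coincides with $w$. Two solutions with the same asymptotic data have frames $X$ which differ by a rotation independent of $s$. After applying this rotation, they solve the same system \eqref{eq-FuchsianSystem}, and so they agree.

Last, the metric and the scalar field defined by $w$ are holomorphic in $z$. As in Step 2 of the proof of Theorem \ref{thm-Data},
$$|(h^\circ)^{-1}h-\Id|+|\phi-\phi^\circ|\le Ct^\alpha\quad\text{for }|z|\le2.$$
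Their Taylor coefficients at $z=0$ are $h_j$ and $\phi_j$. Indeed, at order $z^j$, \eqref{eq-System} determines $\tr\varepsilon$, then $\varepsilon$ and $\varpi$, and then $\Theta$ and $\chi$ from the lower orders, by integration from $t=0$. The Cauchy estimates on $|z|=2$ complete the proof.
\end{proof}

\section{The Global Results}\label{sec-Global}

In this section, we combine the local results. We use three standard facts.

(a) The development of analytic data is analytic. This follows, in wave coordinates, from the theorem of Alinhac and M\'etivier \cite{AM} that a smooth solution of an analytic hyperbolic system with analytic Cauchy data is analytic in the domain of determinacy.

(b) A smooth map from a closed analytic manifold to an analytic manifold is a $C^\infty$-limit of analytic maps. This follows from the embedding theorem of Grauert \cite{Grauert}.

(c) (Cauchy stability; see Chapter 15 of \cite{R09}.) If initial data converge in $C^\infty$, and a spacelike Cauchy hypersurface is given in the development of the limit, then the approximating developments eventually contain Cauchy hypersurfaces whose induced data converge in $C^\infty$ to those of the given one.

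We call a smooth spacelike Cauchy hypersurface with $\theta>0$, parametrized by $\Sigma$, {\it admissible} if the following holds. There are finitely many analytic charts, defined near $\bar B_3$, whose balls $B_1$ cover $\Sigma$, and in each chart a smooth orthonormal frame for which \eqref{eq-Hypothesis} holds, with some $\sigma,\Lambda$ and the corresponding $m,\delta$. This condition is open under $C^{m+1}$-perturbations of the induced data and of the frames.

\begin{theorem}\label{thm-Admissible}
If the development of analytic initial data contains an admissible hypersurface, then it has a Fuchsian singularity.
\end{theorem}

\begin{proof}
By (a) and (b), we may assume that the admissible hypersurface is analytically embedded. We approximate the frames by analytic ones and orthonormalize them. Then Theorem \ref{thm-Uniform} applies in each chart. The local solutions $(N,h,\phi)$ solve the same tensorial Cauchy problem, so they agree on overlaps. They define an analytic solution on $[0,\infty)\times\Sigma$. It is globally hyperbolic, as its slices are compact, and hence it embeds in the development.

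The functions $t$ in Theorem \ref{thm-Gaussian} agree on overlaps, by uniqueness. The point $y\in\Sigma$ is the limit of $x$ along the gradient line of $t$, and so it is globally defined as well. The map $y(\tau,\cdot)$ tends to the identity in $C^1$, and $t$ decreases to zero along each gradient line. Hence $(t,y)$ identifies a neighborhood of $\tau=\infty$ with $(0,t_0]\times\Sigma$. By Theorem \ref{thm-Data} and \eqref{eq-Limits}, \eqref{eq-Fuchsian} holds with analytic asymptotic data defined on all of $\Sigma$.

It remains to see that this region is the entire past of $\{t=t_0\}$. By \eqref{eq-G}, the Gauss and Codazzi equations, and \eqref{eq-Einstein}, the frame components of $t^2\operatorname{Riem}_g$ converge to those of the Kasner solution with the same exponents. Hence, uniformly on $\Sigma$,
$$t^4|\operatorname{Riem}_g|^2\to4\sum_Ip_I^2(1-p_I)^2+4\sum_{I<J}p_I^2p_J^2.$$
The limit is positive, because $\sum p_I=1$ and every $p_I<1$. A past directed causal curve can leave the region only as $t\to0$. Since the curvature blows up there, no compact causal curve in the development does so.
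\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-Analyticity}]
We show that the hypersurfaces in the definition of quiescence are eventually admissible. Fix $y_0\in\Sigma$, and let $p_I$, $\ell_I$, $\ell_{IJB}$ and $\sigma_0$ be formed from the limit of $\widehat\cK$ at $y_0$. Set $\eta=\sigma_0/12$. In a fixed neighborhood of $y_0$, and far enough along the sequence, the eigenvalues of $\widehat\cK$ are within $\eta$ of the $p_I$, and they separate into groups corresponding to the distinct $p_I$. Choose $\widehat\cH$-orthonormal frames $\{X_I\}$ adapted to these groups, which are bounded in each $C^m$ together with their coframes.

The frame $e_I=\theta^{\widehat\cK}X_I$ is $h$-orthonormal. With $N=1/\theta$, we have $K_{IJ}=\widehat\cH(\widehat\cK X_I,X_J)$ and $\pi=-\widehat\Psi$. So $P$ is bounded in each $C^m$. Differentiating $E_I=\theta^{\widehat\cK-\Id}X_I$ produces only powers of $\log\theta$, by (i). Hence $E_I$ and all its derivatives are $O(\theta^{-\ell_I+2\eta})$. Likewise, the $B$-th element of the dual coframe and all its derivatives are $O(\theta^{\ell_B+2\eta})$. All derivatives of $\log\theta$ and of $\phi=\widehat\Phi-\widehat\Psi\log\theta$ are $O(\log\theta)$. Since $\ell_I+\ell_J-\ell_B\ge\sigma_0$ for $I\ne J$, all derivatives of $Z$ are $O(\theta^{-\sigma_0/2})$.

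We cover $\Sigma$ by finitely many charts contained in such neighborhoods. We then fix $\sigma$, and successively $m$, $\Lambda$ and $\delta$. Far enough along the sequence, \eqref{eq-Hypothesis} holds in every chart, and Theorem \ref{thm-Admissible} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-Open}]
Consider analytic data whose development has a Fuchsian singularity. By Lemma \ref{lemma-Converse}, Condition (G) holds near each point of $\Sigma$, and $t\theta=\tr K=1+\cO$. So replacing the lapse $t$ by $1/\theta$ changes $P$ and $Z$ by terms in $\cO$. By the Cauchy estimates, $P$ stays bounded and $Z$ tends to zero in every $C^m$ as $t\to0$. Hence some level set of $t$ is admissible. By (c), the developments of all sufficiently close data also contain an admissible hypersurface. If these data are analytic, Theorem \ref{thm-Admissible} applies.
\end{proof}

\appendix

\section{Product Estimates}\label{sec-Appendix}

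Here we record the inequalities used in Section \ref{sec-Uniform}. We take $\|u\|_{H^m}^2=\sum_{|\gamma|\le m}\|\partial^\gamma u\|_{L^2}^2$.

\begin{lemma}\label{lemma-Calculus}
On a ball in $\mathbb R^d$ of radius between $2$ and $3$, and for $m>d/2+1$ and $|\gamma|\le m$,
\begin{gather}
\|uv\|_{H^m}\le2\|u\|_{L^\infty}\|v\|_{H^m}+C\|v\|_{L^\infty}\|u\|_{H^m},\label{eq-A1}\\
\|\partial^\gamma(u\,\partial v)-u\,\partial^\gamma\partial v\|_{L^2}\le C\big(\|u\|_{C^1}\|v\|_{H^m}+\|v\|_{C^1}\|u\|_{H^m}\big),\label{eq-A2}\\
\|u\|_{C^1}\le C\|u\|_{L^\infty}^{1-b}\|u\|_{H^m}^b,\qquad b=(m-d/2)^{-1},\label{eq-A3}
\end{gather}
where $C$ depends only on $d$ and $m$.
\end{lemma}

\begin{proof}
The inequality \eqref{eq-A3} is a Gagliardo--Nirenberg inequality \cite{Nirenberg}, and so is
$$\|\partial^ju\|_{L^{2l/j}}\le C\|u\|_{L^\infty}^{1-j/l}\|u\|_{H^l}^{j/l},\qquad 0\le j\le l.$$
With the H\"older inequality, it gives
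$$\|\partial^ju\,\partial^{l-j}v\|_{L^2}\le C\big(\|u\|_{L^\infty}\|v\|_{H^l}\big)^{1-j/l}\big(\|v\|_{L^\infty}\|u\|_{H^l}\big)^{j/l}.$$
For $j\ge1$ and any $\eta>0$, the right side is at most $\eta\|u\|_{L^\infty}\|v\|_{H^l}+C_\eta\|v\|_{L^\infty}\|u\|_{H^l}$. In the Leibniz expansion of $uv$, the terms with $j=0$ contribute at most $\|u\|_{L^\infty}\|v\|_{H^m}$. Taking $\eta$ small, we obtain \eqref{eq-A1}. For \eqref{eq-A2}, we apply the same product estimate to $\partial u$ and $\partial v$, with $l\le m-1$.
\end{proof}

\end{document}
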